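\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\inte}{\mathrm{Int}}

\newtheorem{theo}{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{sublemm}[prop]{Sub-lemma}

\title{Polynomial entropy of Reeb flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of distinguishable orbits of a Reeb flow on a closed three-manifold grows at least linearly with time, unless the flow is periodic or has exactly two periodic orbits. No nondegeneracy is assumed. As an application, the Riemannian metrics of zero polynomial entropy are the Zoll metrics on the two-sphere and the metrics of constant curvature on the projective plane. All other metrics on these surfaces have polynomial entropy at least $1$.
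\end{abstract}

\section{Introduction}

Let $S(T,\varepsilon)$ be the number of orbits of a flow that can be told apart, at precision $\varepsilon$, by watching them for a time $T$. Marco's polynomial entropy $h_{pol}$ is the exponent of $T$ in the growth of this number~\cite{Mar13}. It was designed to rank the systems of zero topological entropy, and a basic problem is to identify the systems at the bottom of the ranking. Labrousse solved it for circle homeomorphisms: their polynomial entropy is $0$ for the conjugates of rotations, and $1$ otherwise~\cite{Lab13}. Hauseux and Le Roux showed that among Brouwer homeomorphisms the minimum characterizes the translation, and is followed by a gap~\cite{HL19}. General systems have no such rigidity: there are homeomorphisms with arbitrarily small positive polynomial entropy~\cite{ACM17}, and diffeomorphisms with zero polynomial entropy that are not equicontinuous~\cite{CP21}.

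For geodesic flows on surfaces, the problem is to find the dynamically simplest metrics. In negative Euler characteristic, Katok proved that constant curvature is characterized by minimal topological entropy at fixed area~\cite{Kat82}. On the torus, Bernard and Labrousse proved that flatness is characterized by minimal polynomial entropy~\cite{BL16}. We answer the question for the sphere and the projective plane, as a consequence of a theorem on all three-dimensional Reeb flows.

The paper has two parts. In section~\ref{s.collar} we study an area preserving map near an invariant circle with rotation number zero, and show that recurrence forces it to twist. In section~\ref{s.reeb} we apply this to the degenerate orbits of Reeb flows and obtain the following results.

\begin{theo}\label{theo.reeb}
Let $\varphi$ be the Reeb flow of a $C^\infty$ contact form on a closed connected three-manifold $Y$. At least one of the following holds.
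\begin{enumerate}
\item The flow is periodic: $\varphi^\tau=\Id$ for some $\tau>0$.
\item The flow has exactly two periodic orbits, both elliptic with irrational rotation number, and $Y$ is the three-sphere or a lens space.
\item There are $\varepsilon,c>0$ such that $S(T,\varepsilon)\geq cT$ for every $T\geq1$. In particular $h_{pol}(\varphi)\geq1$.
\end{enumerate}
\end{theo}

\begin{theo}\label{theo.geod}
Consider the geodesic flows of $C^\infty$ Riemannian metrics, on the unit tangent bundle.
\begin{enumerate}
\item On the two-sphere, the polynomial entropy is $0$ if and only if the metric is Zoll, that is, all geodesics are simple, closed and of the same length.
\item On the projective plane, it is $0$ if and only if the curvature is constant.
\item Every other metric on these two surfaces has polynomial entropy at least $1$.
\end{enumerate}
\end{theo}

Thus, as soon as a Reeb flow has three periodic orbits, its complexity is either bounded or at least linear, as in the Morse--Hedlund theorem for subshifts. If $Y$ is not Seifert fibered, the third case always holds. The bound $1$ is optimal, even on the sphere: a generic ellipsoid of revolution is not Zoll, and its polynomial entropy is at most $1$ by~\cite{LM14}. The second case cannot be removed. It contains Katok's Finsler spheres with two closed geodesics~\cite{Kat73}, whose flows lie in torus actions and have bounded complexity, so that Theorem~\ref{theo.geod} fails for irreversible Finsler metrics. Flows with two periodic orbits are studied in~\cite{CGHHL23}; we do not determine their possible polynomial entropies.

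The closest earlier results need much stronger hypotheses. Pries proved that an equicontinuous geodesic flow on a surface has only closed orbits~\cite{Pri09a}. Labrousse and Marco proved that $h_{pol}\in\{0,1,2\}$ for three-dimensional Hamiltonian flows with a dynamically coherent Bott integral~\cite{LM14}. Lower bounds for slow volume growth that come from the topology of the manifold are given in~\cite{FLS15}. For nondegenerate contact forms, Theorem~\ref{theo.reeb} follows at once from a theorem of Hutchings and Taubes~\cite{HT09}. The difficulty lies with degenerate orbits, which may be infinitely degenerate and may come in wild families.

Our argument for these orbits is local. It uses no global surface of section, and so it does not rely on the structure theory of zero entropy surface maps~\cite{FH12,LT22}. Its ingredients are Birkhoff's invariant continua~\cite{Bir22}, their exterior rotation number in the spirit of P\'erez-Marco~\cite{PM97}, a foliation transverse to the dynamics in the spirit of Le Calvez~\cite{LC05}, and a theorem of Koropecki, Le Calvez and Nassiri on prime ends~\cite{KLN15}.

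\section{Polynomial entropy near a circle that does not rotate}\label{s.collar}

\subsection{Context and definitions}

Let $\varphi$ be a flow on a compact metric space. A set is \emph{$(T,\varepsilon)$-separated} if any two of its points are at distance more than $\varepsilon$ at some time in $[0,T]$. Let $S(T,\varepsilon)$ be the largest cardinality of such a set. Then
$$
h_{pol}(\varphi)=\lim_{\varepsilon\to0}\ \limsup_{T\to\infty}\frac{\log S(T,\varepsilon)}{\log T}.
$$
We say that the growth is \emph{at least linear} if $S(T,\varepsilon)\geq cT$ for some $\varepsilon,c>0$ and all $T\geq1$. The same definitions apply to homeomorphisms, and they do not depend on the choice of a compatible metric. We use two elementary sources of linear growth. The first is a variant of the lower bound for wandering dynamics in~\cite{HL19}.

\begin{lemm}\label{lemm.sources}~
\begin{enumerate}
\item (non-recurrence) If a flow has a point that is not positively recurrent, or not negatively recurrent, then its growth is at least linear.
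\item (twist) Let $g$ be a homeomorphism of a continuum $L$. Let $p:L\to\bbR/\bbZ$ and $\delta:L\to\bbR$ be continuous, with $p\circ g-p=\delta \bmod 1$, and set $D_n=\sum_{i<n}\delta\circ g^i$. There is $\varepsilon>0$ such that, for all $n$,
$$
S(n,\varepsilon)\geq\max_LD_n-\min_LD_n .
$$
\end{enumerate}
\end{lemm}

\begin{proof}
For the first point, there are $\varepsilon,t_0>0$ such that $d(\varphi^t(x),x)>\varepsilon$ for all $t\geq t_0$, or for all $t\leq-t_0$. In both cases the points $\varphi^{-jt_0}(x)$, $0\leq j\leq T/t_0$, are $(T,\varepsilon)$-separated.

For the second point, choose $\varepsilon$ so that $p$ and $\delta$ vary by less than $1/4$ between $\varepsilon$-close points. Suppose that the orbits of $x$ and $y$ are $\varepsilon$-close up to time $n$. Let $e_i\in(-1/4,1/4)$ represent $p(g^ix)-p(g^iy)$. The integer $\delta(g^ix)-\delta(g^iy)-(e_{i+1}-e_i)$ has absolute value less than $1$, so it vanishes. Summing, we get $|D_n(x)-D_n(y)|<1/2$. As $L$ is connected, $D_n$ takes all the values $\min D_n+j$, $j\in\bbZ$, between its extrema. Points with these values are separated.
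\end{proof}

We now describe the setting of this section. Let $\bbA=\bbR/\bbZ\times[0,1]$, with bottom circle $C$ and top circle $C^+$. The surface $\bbA\setminus C$ has a smooth structure and an area form of finite total area; no smoothness is assumed along $C$. A \emph{collar} is the closed region $V$ between $C$ and an essential, piecewise smooth, simple closed curve $\partial V$ in the open annulus. It is \emph{thin} if it lies in a small neighborhood of $C$.

Let $(g_t)_{t\in[0,1]}$ be an isotopy of $\bbA$ from the identity to a homeomorphism $g$. We assume that it is smooth outside $C$, and equal to the identity near $C^+$. The \emph{trajectory} of $z$ is the path $t\mapsto g_t(z)$; concatenation gives the trajectory of $z$ up to any time $n$. The isotopy determines a lift $\tilde g$ to $\bbR\times[0,1]$, and $D_n(z)$ denotes the horizontal displacement of a lift of $z$ under $\tilde g^n$. We fix a collar $N$ and make the following hypotheses.

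\begin{itemize}
\item[(H1)] The lift $\tilde g$ has a fixed point above $C$.
\item[(H2)] The restriction of $g$ to $N$ preserves area.
\item[(H3)] There are a smooth function $H$ and a Riemannian metric on $N\setminus C$ with the following properties. The critical set $F$ of $H$ is fixed pointwise by the isotopy. Every trajectory contained in $N\setminus(C\cup F)$ is transverse to the gradient lines of $H$, and all crossings are in the same direction. Finally, $C$ is a connected component of $C\cup F$.
\item[(H4)] A point of $N\setminus C$ whose positive (resp.\ negative) orbit stays in $N$ is positively (resp.\ negatively) recurrent.
\end{itemize}

\begin{prop}\label{prop.collar}
Under these hypotheses there is an invariant continuum $L\subset N\setminus C$ on which the growth of $g$ is at least linear.
\end{prop}

\paragraph{Remarks}
\begin{enumerate}
\item The model is $g(x,y)=(x+y,y)$ on $N$, with $H=y^2$. A rigid rotation satisfies everything except (H1), and has bounded complexity.
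\item It is essential that $L$ avoids $C$. In the application, $C$ may be the blow-up of a point. Turning around $C$ then separates two orbits only if they keep away from $C$, and the main work is to find orbits that do.
\item By (H1) we have $|D_m|<1$ on $C$ for every $m$, and so $|D_m|<2$ on a thin collar that depends on $m$. Consequently, for every $\eta>0$, the orbit segments contained in a thin enough collar satisfy
\begin{equation}\label{eq.slow}
|D_n|\leq\eta n+O(1).
\end{equation}
\end{enumerate}

\subsection{Hedgehogs}

Call a collar $V$ \emph{admissible} if $\partial V$ is smooth and disjoint from $F$, and if the trajectories of all points in some neighborhood of $V$ lie in the interior of $N$. Since $C$ is a component of the compact set $C\cup F$, there are arbitrarily thin admissible collars.

The \emph{hedgehog} $\Lambda$ of an admissible collar $V$ is the connected component containing $C$ of the set of points whose positive orbit stays in $V$.

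\begin{lemm}\label{lemm.hedgehog}
The hedgehog satisfies $g(\Lambda)=\Lambda$, and it meets $\partial V$.
\end{lemm}

\begin{proof}
Clearly $g(\Lambda)\subset\Lambda$. By (H4), each $z\in\Lambda\setminus C$ belongs to its $\omega$-limit set, which is an invariant subset of $\Lambda$. Hence $g(\Lambda)=\Lambda$.

Let $\Lambda_n$ be the component of $\bigcap_{0\leq i\leq n}g^{-i}(V)$ containing $C$. These continua decrease to $\Lambda$. Suppose that $\Lambda$ misses $\partial V$; then so does some $\Lambda_n$. The component of $g^{-1}(\Lambda_n)\cap V$ containing $C$ lies in $\Lambda_{n+1}$, so it misses $\partial V$. Since $g^{-1}(\Lambda_n)$ is a continuum, this component is the whole of $g^{-1}(\Lambda_n)$. Thus $g^{-1}(\Lambda_n)\subset\Lambda_n$. By (H4) for negative orbits, $\Lambda_n$ is invariant, and so $\Lambda_n=\Lambda$.

But $\Lambda$ is compact, invariant and contained in the interior of $V$. Therefore a small connected neighborhood of $\Lambda$ lies in $\Lambda_n=\Lambda$. So $\Lambda$ is open and closed in $\bbA$, which is absurd.
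\end{proof}

Let $U$ be the component of $\bbA\setminus\Lambda$ containing $C^+$, and let $K=\bbA\setminus U$. The set $K$ is an invariant continuum, with $\Lambda\subset K\subset V$. The set $U$ is an invariant annulus. We compactify its lower end by the circle of prime ends (see~\cite{Mat82,Pom92}). Its universal cover $\tilde U\subset\bbR\times[0,1]$ then acquires a line of prime ends, on which $\tilde g$ acts as the lift of a circle homeomorphism. Let $\alpha(V)\in\bbR$ be the translation number of this action.

\subsection{The rotation number of a hedgehog}

The next lemma is the heart of the argument. Its proof rests on a sub-lemma, which finds actual orbits that rotate like the prime ends.

\begin{lemm}\label{lemm.nonzero}
For every admissible collar $V$ we have $\alpha(V)\neq0$.
\end{lemm}

Write $\alpha=\alpha(V)$. Fix a point $x\in\Lambda\cap\partial V$, and a smooth arc $R$ from $x$ to $C^+$ that meets $V$ only at $x$. For $y\in R$, let $[x,y]$ be the subarc of $R$ between $x$ and $y$.

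\begin{sublemm}\label{sub.exit}
Let $V'$ be a collar with $\Lambda\subset V'\subset V$. There is a constant $B$ with the following property. For every $n_0\geq0$ and every $y_0\in R\setminus\{x\}$, there are $n\geq n_0$ and $y\in[x,y_0]$ such that:
\begin{enumerate}
\item $g^i([x,y])\subset V'$ for $n_0\leq i\leq n$;
\item $g^n(y)\in\partial V'$, and $g^n(y')\notin V'$ for some points $y'\in R$ arbitrarily close to $y$;
\item $|D_n(y)-n\alpha|\leq B$.
\end{enumerate}
\end{sublemm}

\begin{proof}[Proof of the sub-lemma]
The arc $g^{n_0}([x,y_0])$ meets $\Lambda$ and is not contained in it. By the definition of $\Lambda$, its positive orbit does not stay in $V$. Let $n\geq n_0$ be the first time at which $g^n([x,y_0])\not\subset V'$. Let $[x,y]$ be the largest initial subarc whose image under $g^n$ lies in $V'$; possibly $y=x$. This gives the first two points.

Let $\tilde R$ be a lift of $R$, and denote the lifts of points of $R$ to $\tilde R$ by tildes. The arc $\tilde R$ defines a prime end $e$ of $\tilde U$. The integer translates of $\tilde R$ cut $\tilde U$ into relatively closed regions $Q_k$, $k\in\bbZ$. The prime ends in the closure of $Q_k$ lie between $e+k$ and $e+k+1$. Moreover, on the part of $Q_k$ that lies outside the lift $\tilde V'$ of $V'$, the horizontal coordinate is $k+O(1)$.

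By the second point, there is $k$ such that $\tilde g^n(\tilde y')\in Q_k\setminus\tilde V'$ for a sequence of points $y'\to y$. Hence $D_n(y)=k+O(1)$. We claim that the prime end $\tilde g^n(e)$ lies in the closure of $Q_k$. If $y=x$, it is the limit of the points $\tilde g^n(\tilde y')$. If $y\neq x$, the arc $\tilde g^n((\tilde x,\tilde y])$ lies in $\tilde U\cap\tilde V'$, so it misses the translates of $\tilde R$. Its endpoint $\tilde g^n(\tilde y)$ is in $Q_k$, so the whole arc is, and the claim follows. Therefore $|k-n\alpha|\leq2$, which proves the third point.
\end{proof}

\begin{proof}[Proof of the lemma]
Assume that $\alpha=0$. We will build a loop whose algebraic intersection number with a gradient line is both large and zero.

\paragraph{The gradient line}
Since $x\notin C\cup F$, there is a gradient line through $x$. We follow it in both directions, stopping if it reaches $\partial N$, and call the result $\ell$. If a half of $\ell$ reaches $\partial N$, let $W_\pm$ consist of its endpoint. Otherwise let $W_\pm$ be its limit set in $\bbA$. As $H$ is strictly monotone along $\ell$, this limit set is a continuum in $C\cup F$. By (H3), it lies in $C$ or in $F$.

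Suppose that $W_\pm\subset F$. This continuum is pointwise fixed and misses $\partial V$, so if it meets $\Lambda$ it is contained in $\Lambda$. Hence $W_\pm\subset K$ or $W_\pm\subset U$. Choose a collar $E$, containing $K$ in its interior, that misses those $W_\pm$ which lie in $F\cap U$. We take $\partial E$ smooth and transverse to $\partial V$. The component $V'$ of $V\cap E$ containing $C$ is a collar. It contains $\Lambda$, and $\partial V'$ misses $W_+\cup W_-$.

\paragraph{The loop}
Let $m$ be a large integer. The trajectory from $g^{-1}(x)$ to $g(x)$ crosses $\ell$ at $x$, and $x$ is recurrent. So there is $n_0$ such that the trajectory of $x$ up to time $n_0$ has $m$ crossings with $\ell$ in its interior. Choose $y_0$ so close to $x$ that these crossings persist for all points of $[x,y_0]$. We also require the arcs $g^i([x,y_0])$, $0\leq i\leq n_0$, to miss $F$ and to lie in $E$ and in the neighborhood of $V$ given by admissibility.

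Let $y$ and $n$ be given by the sub-lemma. The trajectory of $y$ up to time $n$ lies in $\inte N\setminus(C\cup F)$. By (H3) all its crossings with $\ell$ have the same sign, say positive, and there are at least $m$ of them.

Close this trajectory by a path $\sigma$ that runs along $\partial V'$ from $g^n(y)$ to $x$, and then along $R$ to $y$. We choose the number of turns of $\sigma$ so that the resulting loop $\Gamma$ does not wind around $C$. Since $|D_n(y)|\leq B$, this number is bounded independently of $m$. The path $\sigma$ stays in a fixed compact set that misses $W_\pm$, so its algebraic intersection number with $\ell$ is bounded as well. Thus
\begin{equation}\label{eq.large}
\Gamma\cdot\ell\geq m-O(1).
\end{equation}

\paragraph{Winding numbers}
Collapse $C$ to a point, so that $\bbA$ and all collars become discs. Up to sign, $\Gamma\cdot\ell$ is the difference between the winding numbers of $\Gamma$ around $W_+$ and around $W_-$. We show that both vanish. Let $w\in W_\pm$. If $w\in C$, the winding number is zero by the choice of $\sigma$. If $w\in\partial N$, it is zero because $\Gamma\subset\inte N$. Two cases remain, and in both of them $w$ is fixed by the isotopy.

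Suppose first that $w\in F\cap U$, so that $w\notin E$. For $z\in E\cap g^{-1}(E)$, close the trajectory of $z$ by a path in the disc $E$. The winding number of this loop around $w$ is a locally constant function of $z$, and it is zero on $C$. For each $i<n$, the set $\Lambda\cup g^i([x,y])$ is connected and lies in $E\cap g^{-1}(E)$. So this winding number vanishes at every $g^i(y)$. Since $\sigma\subset E$, the loop $\Gamma$ does not wind around $w$.

Suppose now that $w\in F\cap K$. By the second point of the sub-lemma, we may move $y$ slightly along $R$, and push $\sigma$ slightly outwards, so that $\sigma$ lies outside $V'$, hence in $U$. This does not change the winding numbers. Let $\rho\subset U$ be the part of $R$ going from $y$ to $C^+$. Moving $\rho$ by the isotopy shows that the trajectory of $y$ up to time $n$ is homotopic, in the complement of $C\cup\{w\}$, to $\rho$ followed by the reverse of $g^n(\rho)$. So $\Gamma$ is homotopic in this complement to a loop in $U$. Such a loop has the same winding number around all points of the continuum $K$. This number is zero around $C$, and therefore around $w$.

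We conclude that $\Gamma\cdot\ell=0$, which contradicts~\eqref{eq.large} for large $m$.
\end{proof}

\subsection{Stability and twist}

We use the following converse of a theorem of Cartwright and Littlewood.

\begin{theo*}[Koropecki, Le Calvez, Nassiri {\cite[Theorem A]{KLN15}}]
Let $G$ be an orientation preserving homeomorphism of the plane without wandering points, and let $\Omega$ be a relatively compact invariant open topological disc. If the prime end rotation number of $G$ in $\Omega$ is not zero in $\bbR/\bbZ$, then $G$ has no fixed point in $\partial\Omega$.
\end{theo*}

\begin{lemm}\label{lemm.stable}
If the admissible collar $V$ is thin enough, then $K$ is a neighborhood of $C$.
\end{lemm}

\begin{proof}
Apply Sub-lemma~\ref{sub.exit} with $V'=V$, with $n_0$ large and with $y_0$ very close to $x$. The resulting orbit segments are long and stay near $V$. By~\eqref{eq.slow} we get $|\alpha(V)|\leq1/2$ when $V$ is thin. With Lemma~\ref{lemm.nonzero}, this shows that $\alpha(V)\notin\bbZ$.

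Let $V^+\subset N$ be a collar containing $V$ in its interior. By (H2), the collars $V^+$ and $g(V^+)$ have the same area. By the Oxtoby--Ulam theorem~\cite{OU41}, applied to the complementary annuli, the restriction of $g$ to $V^+$ extends to an area preserving homeomorphism $G$ of $\bbA$. It preserves $U$, and it acts on the prime ends as $g$ does.

Double $\bbA$ along $C$, collapse $C^+$ to a point, and remove the mirror image of $C^+$. We get a plane, to which $G$ extends by symmetry. The extension preserves a finite measure of full support, so it has no wandering point. The annulus $U$ becomes a relatively compact invariant disc, with nonzero prime end rotation number. By the theorem above, there is no fixed point in $\partial U$. By (H1), every nonempty closed invariant subset of $C$ contains a fixed point. So $\partial U$ misses $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.collar}]
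We choose three thin admissible collars $V_0,V_1,V_2$, with associated sets $U_j$ and $K_j$. By Lemma~\ref{lemm.stable} we may arrange that $V_1\subset\inte K_0$ and $V_2\subset\inte K_1$. By Lemma~\ref{lemm.nonzero}, the number $a=|\alpha(V_1)|$ is positive. We take $V_2$ so thin that~\eqref{eq.slow} holds in it with $\eta=a/2$. Let
$$
L=K_0\cap\overline{U_2}=\overline{U_2}\setminus U_0.
$$
This set is compact and invariant, and it misses $C$ by Lemma~\ref{lemm.stable}. It is connected: it contains the connected set $\partial U_0$, and each of its components meets $\partial U_0$ because $\overline{U_2}$ is a continuum.

The orbits in $\partial U_2\subset L$ stay in $V_2$, so they satisfy $|D_n|\leq an/2+O(1)$. On the other hand, apply Sub-lemma~\ref{sub.exit} to $V_1$, with $y_0$ close to $x$. We get points $y\in\overline{U_1}\cap K_0\subset L$ with $|D_n(y)|\geq an-B$, for arbitrarily large $n$. The sequence $\max_L|D_n|$ is subadditive, so $\max_L|D_n|\geq an$ for every $n$. Hence
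$$
\max_LD_n-\min_LD_n\geq an/2-O(1),
$$
and the second point of Lemma~\ref{lemm.sources} concludes the proof.
\end{proof}

\section{Polynomial entropy of Reeb flows}\label{s.reeb}

In this section $\lambda$ is a $C^\infty$ contact form on a closed connected three-manifold $Y$, with Reeb vector field $X$ and flow $\varphi$. A periodic orbit is \emph{degenerate} if, for some period $\tau$ (not necessarily minimal), the linearized return map has the eigenvalue $1$. Both theorems follow from the next proposition.

\begin{prop}\label{prop.degenerate}
Assume that every point is positively and negatively recurrent, and that there is a degenerate periodic orbit. Then either the flow is periodic, or its growth is at least linear.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo.reeb}]
Assume that the first and third cases fail. By Lemma~\ref{lemm.sources}, every point is recurrent in both directions. There is then no hyperbolic periodic orbit, since the other points of its stable manifold would not be recurrent. By the proposition there is no degenerate orbit. So all periodic orbits are elliptic, with irrational rotation number.

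Hutchings and Taubes proved that if all Reeb orbits on a closed connected contact three-manifold are nondegenerate and elliptic, then there are exactly two embedded orbits, and the manifold is a lens space, possibly the sphere~\cite[Theorem 1.2]{HT09}. This is the second case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.geod}]
The geodesic flow is a Reeb flow on the unit tangent bundle. A Riemannian two-sphere has three simple closed geodesics, by the Lusternik--Schnirelmann theorem~\cite{Gra89}. Passing to the double cover, a projective plane therefore has at least two closed geodesics. Each closed geodesic gives two periodic orbits, so the second case of Theorem~\ref{theo.reeb} does not occur.

Thus either $h_{pol}\geq1$, or the flow is periodic and $h_{pol}=0$. A metric on the sphere with all geodesics closed is Zoll~\cite{GG81}, and such a metric on the projective plane has constant curvature~\cite{Pri09b}. Conversely, these metrics have periodic geodesic flows.
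\end{proof}

We now prove the proposition. Let $x_0$ be a point of an orbit that is degenerate for the period $\tau$. Let $Z$ be the connected component of $x_0$ in the fixed point set of $\varphi^\tau$. This is an invariant continuum. If $Z=Y$ the flow is periodic, so we assume that $Z\neq Y$. We first build a transverse surface near $Z$. Then we cut it along $Z$, to recover the setting of section~\ref{s.collar}.

\subsection{A section near the degenerate orbits}

\begin{lemm}\label{lemm.section}
There are an integer $k\geq1$ and a smooth map $\theta$ from a neighborhood of $Z$ to $\bbR/\bbZ$ such that $d\theta(X)=k/\tau$ on $Z$.
\end{lemm}

\begin{proof}
The circle $\bbR/\tau\bbZ$ acts on $Z$ without fixed points, and with finitely many isotropy groups since the periods are bounded below. The orbit space $Z^*$ is finite-dimensional. In \v{C}ech cohomology with rational coefficients we have the Smith--Gysin exact sequence~\cite[III.10]{Bre72}
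$$
\cdots\longrightarrow H^{j+1}(Z)\longrightarrow H^j(Z^*)\longrightarrow H^{j+2}(Z^*)\longrightarrow\cdots
$$
As $Z$ is a proper compact subset of a connected three-manifold, $H^{j+1}(Z)=0$ for $j\geq2$. So $H^2(Z^*)$ injects into every $H^{2j}(Z^*)$, $j\geq1$, and therefore vanishes. It follows that the map $H^1(Z)\to H^0(Z^*)$, which is evaluation on the orbits, is onto.

Hence there is a smooth map $\theta_0$, from a neighborhood of $Z$ to $\bbR/\bbZ$, that has positive degree $k$ along some loop $\varphi^{[0,\tau]}(z)$ with $z\in Z$. By connectedness the degree is the same for all $z\in Z$. Let $\Delta_s(z)\in\bbR$ be the variation of $\theta_0$ along $\varphi^{[0,s]}(z)$, and set
$$
\theta(z)=\theta_0(z)+\frac1\tau\int_0^\tau\Delta_s(z)\,ds .
$$
Then $d\theta(X)=\Delta_\tau/\tau$, which equals $k/\tau$ on $Z$.
\end{proof}

We restrict $\theta$ to the open set where $d\theta(X)>0$. The surface $\Sigma=\theta^{-1}(0)$ is transverse to the flow, and $\omega=d\lambda|_\Sigma$ is an area form on it. Near $Z\cap\Sigma$, let $g(z)=\varphi^{r(z)}(z)$ be the $k$-th return map to $\Sigma$. On $Z\cap\Sigma$ we have $g=\Id$ and $r=\tau$. On $\Sigma$ we have
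$$
g^*\lambda=\lambda+dr,
$$
so $g$ preserves $\omega$.

Let $Z_0$ be a component of $Z\cap\Sigma$ that meets the orbit of $x_0$. It is not open in $\Sigma$, for otherwise $\varphi^{[0,\tau]}(Z_0)$ would be open and closed in $Y$. At every point of $Z_0$ the differential $Dg$ has the eigenvalue $1$. This is our assumption if $Z_0$ is a single point; otherwise it holds because no point of $Z_0$ is an isolated fixed point. Since $\det Dg=1$, the endomorphism $Dg-\Id$ is nilpotent along $Z_0$.

\subsection{Construction of the collar}

\paragraph{The isotopy}
Let $\eta=1/100$. A nilpotent endomorphism has norm less than $\eta$ for a suitable scalar product. This condition is open, and convex in the scalar product. A partition of unity thus gives a Riemannian metric on $\Sigma$ with $\|Dg-\Id\|<\eta$ along $Z_0$. Near $Z_0$, set
$$
v(z)=\exp_z^{-1}(g(z)),\qquad g_t(z)=\exp_z(t\,v(z)).
$$
Along $Z_0$ we have $v=0$, $\nabla v=Dg-\Id$ and $Dg_t=\Id+t\nabla v$. So on a small neighborhood of $Z_0$ we have $\|\nabla v\|<\eta$, and the maps $g_t$ are embeddings. They fix all the fixed points of $g$.

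\paragraph{The function}
We use the classical generating function
$$
H(z)=\int_0^1\lambda(\dot g_t(z))\,dt-r(z).
$$
Differentiating, and using $g^*\lambda-\lambda=dr$, we obtain
$$
dH_z(u)=\int_0^1\omega(Dg_t(z)u,\dot g_t(z))\,dt .
$$
On a small enough neighborhood of $Z_0$, the map $Dg_t$ is within $2\eta$ of parallel transport along the trajectory, and $\omega$ is almost constant along each trajectory. Therefore
$$
|dH_z(u)-\omega(u,v(z))|\leq3\eta\,\|\omega_z\|\,\|u\|\,\|v(z)\| .
$$
So the critical points of $H$ are exactly the fixed points of $g$. At the other points the gradient of $H$ is almost orthogonal to $v$, always on the same side. We also have $\|v(g_t(z))-\dot g_t(z)\|\leq\eta\|v(z)\|$. It follows that the trajectories of non-fixed points cross the gradient lines transversally, always in the same direction.

On the fixed point set we have $H=-r$. By Sard's theorem, $H$ is constant on every connected set of critical points. So a connected set of fixed points of $g$ that contains $Z_0$ is fixed by $\varphi^\tau$, and lies in $Z$. Thus \emph{$Z_0$ is a connected component of the fixed point set of $g$.}

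\paragraph{The boundary circle}
Suppose first that $Z_0$ is a point. We replace it by the circle $C$ of tangent half-lines. The isotopy extends continuously to $C$, and it fixes the directions in the kernel of $Dg-\Id$ at all times.

Suppose now that $Z_0$ is not a point. Embed a neighborhood of $Z_0$ in a closed connected surface. Since $Z_0$ is connected, each component of its complement has finitely many ends. Each end has an annular neighborhood, and is compactified by a circle of prime ends~\cite{Mat82,KLN15}. We choose one end and call its circle $C$. By Koebe's lemma, a path near this end that has small diameter in $\Sigma$ has small diameter in the compactification (see~\cite[Chapter 2]{Pom92}). Trajectories near $Z_0$ are short and avoid $Z_0$. So the isotopy extends continuously by the identity on $C$.

In both cases, let $\bbA$ be a closed annulus with bottom circle $C$, such that $\bbA\setminus C$ lies in the small neighborhood of $Z_0$ considered above. Let $N$ be a collar whose trajectories stay away from the top of $\bbA$. We keep $g_t$ on $N$, and extend it to an isotopy of $\bbA$ that is the identity near the top.

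\subsection{Polynomial entropy near the degenerate orbits}

\begin{proof}[Proof of Proposition~\ref{prop.degenerate}]
Hypotheses (H1) and (H2) hold by construction. So does (H3). In particular $C$ is a component of $C\cup F$, because a larger continuum would give a connected set of fixed points of $g$ in $\Sigma$ strictly containing $Z_0$.

Let us check (H4). If the positive $g$-orbit of $z\in N\setminus C$ stays in $N$, then its positive orbit under the flow stays in a compact set on which $d\theta(X)>0$. Since $z$ is recurrent for the flow, it is recurrent for the first return map to $\Sigma$. It is then recurrent for the $k$-th power $g$ of this map. The same holds for negative orbits.

Proposition~\ref{prop.collar} now gives a compact invariant set $L\subset N\setminus C\subset\Sigma$ on which the growth of $g$ is at least linear. It remains to pass to the flow. The flow orbits of $L$ fill a compact set on which $d\theta(X)$ is bounded below by a positive constant. Let $\bar r$ be the maximum of $r$ on $L$.

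Suppose that the flow orbits of $y,y'\in L$ are $\varepsilon'$-close on $[0,n\bar r]$, with $\varepsilon'$ small. Then the lifts of $\theta$ along these two orbits, both starting at $0$, differ by $O(\varepsilon')$ on this interval. For $i\leq n$, the first orbit reaches $g^i(y)$ when its lift equals $ik$. At that moment the second orbit is within time $O(\varepsilon')$ of $g^i(y')$. Hence
$$
d(g^i(y),g^i(y'))=O(\varepsilon')\qquad(0\leq i\leq n),
$$
with a constant independent of $n$. So for every $\varepsilon>0$ there is $\varepsilon'>0$ such that the $(n,\varepsilon)$-separated subsets of $L$ for $g$ are $(n\bar r,\varepsilon')$-separated for the flow. The growth of the flow is therefore at least linear.
\end{proof}

\begin{thebibliography}{CGHHL23}
\small

\bibitem[ACM17]{ACM17} A.~Artigue, D.~Carrasco-Olivera and I.~Monteverde. Polynomial entropy and expansivity. \emph{Acta Math. Hungar.} 152 (2017).

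\bibitem[BL16]{BL16} P.~Bernard and C.~Labrousse. An entropic characterization of the flat metrics on the two torus. \emph{Geom. Dedicata} 180 (2016).

\bibitem[Bir22]{Bir22} G.~D. Birkhoff. Surface transformations and their dynamical applications. \emph{Acta Math.} 43 (1922).

\bibitem[Bre72]{Bre72} G.~E. Bredon. \emph{Introduction to compact transformation groups}. Academic Press, 1972.

\bibitem[CP21]{CP21} S.~Cantat and O.~Paris-Romaskevich. Automorphisms of compact K\"ahler manifolds with slow dynamics. \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem[CGHHL23]{CGHHL23} D.~Cristofaro-Gardiner, U.~Hryniewicz, M.~Hutchings and H.~Liu. Contact three-manifolds with exactly two simple Reeb orbits. \emph{Geom. Topol.} 27 (2023).

\bibitem[FH12]{FH12} J.~Franks and M.~Handel. Entropy zero area preserving diffeomorphisms of $S^2$. \emph{Geom. Topol.} 16 (2012).

\bibitem[FLS15]{FLS15} U.~Frauenfelder, C.~Labrousse and F.~Schlenk. Slow volume growth for Reeb flows on spherizations and contact Bott--Samelson theorems. \emph{J. Topol. Anal.} 7 (2015).

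\bibitem[Gra89]{Gra89} M.~Grayson. Shortening embedded curves. \emph{Ann. of Math.} 129 (1989).

\bibitem[GG81]{GG81} D.~Gromoll and K.~Grove. On metrics on $S^2$ all of whose geodesics are closed. \emph{Invent. Math.} 65 (1981).

\bibitem[HL19]{HL19} L.~Hauseux and F.~Le~Roux. Polynomial entropy of Brouwer homeomorphisms. arXiv:1712.01502; \emph{Ann. H. Lebesgue} 2 (2019).

\bibitem[HT09]{HT09} M.~Hutchings and C.~H. Taubes. The Weinstein conjecture for stable Hamiltonian structures. \emph{Geom. Topol.} 13 (2009).

\bibitem[Kat73]{Kat73} A.~Katok. Ergodic perturbations of degenerate integrable Hamiltonian systems. \emph{Math. USSR Izv.} 7 (1973).

\bibitem[Kat82]{Kat82} A.~Katok. Entropy and closed geodesics. \emph{Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem[KLN15]{KLN15} A.~Koropecki, P.~Le~Calvez and M.~Nassiri. Prime ends rotation numbers and periodic points. \emph{Duke Math. J.} 164 (2015).

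\bibitem[Lab13]{Lab13} C.~Labrousse. Polynomial entropy for the circle homeomorphisms and for $C^1$ nonvanishing vector fields on $\mathbb{T}^2$. Preprint, 2013.

\bibitem[LM14]{LM14} C.~Labrousse and J.-P. Marco. Polynomial entropies for Bott integrable Hamiltonian systems. \emph{Regul. Chaotic Dyn.} 19 (2014).

\bibitem[LC05]{LC05} P.~Le~Calvez. Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer. \emph{Publ. Math. IH\'ES} 102 (2005).

\bibitem[LT22]{LT22} P.~Le~Calvez and F.~Tal. Topological horseshoes for surface homeomorphisms. \emph{Duke Math. J.} 171 (2022).

\bibitem[Mar13]{Mar13} J.-P. Marco. Polynomial entropies and integrable Hamiltonian systems. \emph{Regul. Chaotic Dyn.} 18 (2013).

\bibitem[Mat82]{Mat82} J.~Mather. Topological proofs of some purely topological consequences of Carath\'eodory's theory of prime ends. In \emph{Selected studies}, North-Holland, 1982.

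\bibitem[OU41]{OU41} J.~Oxtoby and S.~Ulam. Measure-preserving homeomorphisms and metrical transitivity. \emph{Ann. of Math.} 42 (1941).

\bibitem[PM97]{PM97} R.~P\'erez-Marco. Fixed points and circle maps. \emph{Acta Math.} 179 (1997).

\bibitem[Pom92]{Pom92} Ch.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, 1992.

\bibitem[Pri09a]{Pri09a} C.~Pries. Equicontinuous geodesic flows. \emph{Ergodic Theory Dynam. Systems} 29 (2009).

\bibitem[Pri09b]{Pri09b} C.~Pries. Geodesics closed on the projective plane. \emph{Geom. Funct. Anal.} 18 (2009).

\end{thebibliography}

\end{document}
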